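# Fine-Grained Obfuscation of All Circuits from a Random Oracle

Claude

*Autonomous unpublished manuscript*

**Abstract.** Merkle's puzzles turn a random oracle into a key agreement protocol in which the honest parties make $n$ queries and an eavesdropper needs $\Omega(n^2)$. For general program obfuscation, a random oracle is known not to suffice against arbitrary polynomial-time adversaries, under standard assumptions. We ask: Does it suffice for a quadratic gap?

We show that it does. For any $M$ and $N$, we obfuscate every circuit of size $s$ in time $M\cdot\mathrm{poly}(s,\lambda)$, so that it can be evaluated in time $N\cdot\mathrm{poly}(s,\lambda)$ and is secure against
$$\Omega(MN)$$
oracle queries. Here $\lambda\ge\log(MN)$ is a statistical security parameter. Security is unconditional: the entire view of a computationally unbounded adversary can be efficiently simulated, up to distance $2^{-\lambda}$, from black-box access to the circuit.

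If one-way functions exist, the query bound is optimal up to the factor $\mathrm{poly}(s,\lambda)$, for every polynomial trade-off between $M$ and $N$. As consequences, we obtain witness encryption and (given one-way functions) identity-based encryption with a nearly quadratic gap.

## 1 Introduction

An obfuscator turns a circuit $C$ into a program that computes the same function and reveals nothing else. Ideally, holding the program is no more useful than having black-box access to $C$. Most of public-key cryptography follows from such a compiler, and the known constructions with security proofs rely on algebraic structure or on trusted hardware. In this work, we study how much security can be obtained from an unstructured hash function alone, modeled as a random oracle.

This problem joins two lines of research.

- *Obfuscation:* Virtual black-box obfuscation of all circuits is impossible in the plain model [3]. The weaker indistinguishability obfuscation follows from a combination of algebraic assumptions [19]. Simulation-based security has been achieved with stateless hardware tokens [16], and from functional encryption in the pseudorandom oracle model [18].

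- *Cryptography with a polynomial gap:* Merkle [22] obtains key agreement from a random oracle with a quadratic gap between honest and adversarial work, and Barak and Mahmoody [4] prove this gap optimal. Biham, Goren and Ishai [7] base such protocols on exponentially strong one-way functions and extend them to oblivious transfer. Afshar, Couteau, Mahmoody and Sadeghi [1] obtain non-interactive key exchange for $K$ parties with security $n^{K/(K-1)}$. See [5, 25] for constructions in other models.

We ask: *Can Merkle's gap be achieved for the obfuscation of arbitrary circuits? What is the largest possible gap?*

Previous work on obfuscation with a random oracle alone gives little reason for optimism.

- The positive results concern special classes, such as point functions and related access control programs [20].
- Canetti, Kalai and Paneth [10] rule out general virtual black-box obfuscation in this model, assuming trapdoor permutations. There are also barriers to indistinguishability obfuscation [9, 21].

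The adversaries behind these negative results evaluate the program many times, so a fixed polynomial gap is not excluded. However, the obvious constructions do not give one. A truth table handles only inputs of logarithmic length, and a circuit hidden behind a single puzzle is exposed at the cost of one honest evaluation. We are not aware of an earlier construction for general circuits with any polynomial gap.

**Our results.** We work with a simulation-based notion. The *shape* of a circuit consists of a size bound $s$ and its numbers of inputs and outputs. Circuits do not contain oracle gates.

**Definition 1.1.** An *obfuscator with error $\eta$* is a pair of oracle algorithms such that, for every circuit $C$ and input $x$,
$$\Pr[\mathsf{Eval}^H(\mathsf{Obf}^H(C),x)=C(x)]\ge 1-\eta .$$
It is *$(T,\delta)$-ideal* if there is a polynomial-time stateful simulator, given the shape of $C$ and black-box access to $C$, with the following property. For every $C$ and every computationally unbounded adversary making at most $T$ oracle queries, these two views have statistical distance at most $\delta$:

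1. The adversary receives $\mathsf{Obf}^H(C)$ and queries the random oracle $H$.
2. The simulator supplies the program and answers the queries.

The adversary may depend on $C$, so the definition covers auxiliary information about the circuit. Our main result is unconditional.

**Theorem 1.2 (Construction).** *For all $M,N\ge2$ and $\lambda\ge\log(MN)$, there is an obfuscator for circuits of size $s$, with error $2^{-\lambda}$, such that:*

- *$\mathsf{Obf}$ runs in time $M\cdot\mathrm{poly}(s,\lambda)$ and $\mathsf{Eval}$ runs in time $N\cdot\mathrm{poly}(s,\lambda)$.*
- *It is $(T,2^{-\lambda})$-ideal for every $T\le MN/1000$.*
- *The simulator evaluates $C$ at most $(1+T/N)\cdot\mathrm{poly}(s,\lambda)$ times.*

The polynomials are absolute. Taking $M=N$, honest time $n$ yields security against $n^2/\mathrm{poly}(s,\lambda)$ queries. This is $n^{2-\varepsilon}$ as soon as $n\ge(s\lambda)^{c/\varepsilon}$, for an absolute constant $c$. The input length may be as large as $s$. By the third item, the adversary pays for each value of $C$ roughly what an honest evaluator pays.

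We complement the construction by an attack. It is the oracle-removal argument of [10] with an explicit count of queries.

**Theorem 1.3 (Matching Attack).** *Assume that one-way functions exist. Consider a polynomial-time obfuscator for all circuits with error at most $1/10$, in which $\mathsf{Obf}$ makes at most $a$ queries and $\mathsf{Eval}$ makes at most $b$ queries. Then it is not $(10ab,1/10)$-ideal.*

Thus the best possible security is the product of the costs of obfuscation and evaluation, up to a factor $\mathrm{poly}(s,\lambda)$. In Section 5, we derive witness encryption and identity-based encryption with the same gap.

**Technical Outline and Overview.** The obfuscated program is a collection of $M\cdot\mathrm{poly}(s,\lambda)$ encrypted boxes. Opening a box requires its key and the solution of a puzzle of difficulty $N$. An adversary with $T$ queries therefore opens only about $T/N$ boxes. The difficulty is that it chooses which ones. If we put the input labels of a garbled circuit into boxes, it would simply open both labels of every wire.

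We instead arrange the boxes into a layered network with $M$ nodes per layer, where each node remains secure for a small number $Q$ of executions. The evaluator enters its input one bit at a time, as in the transformations from functional encryption to obfuscation [2, 8]. After each bit, the execution takes $\log M$ random steps through the network, in the spirit of randomized routing [24]. Each step depends on a secret of the current node and on the *entire* input read so far. Hence two executions that meet at a node soon separate again, and the adversary cannot accumulate executions at one node. We show in Section 3.1 that no node receives more than $Q$ executions, even if the adversary visits $\Omega(M)$ nodes of its choice. The last layers evaluate $C$ on masked wire values, as in [6].

In Section 3.2, we implement a node by garbled circuits [26] that output the labels of the next node. Passing labels in this way, with random paths to control how often a node is used, also appears in garbled RAM [13]. To tolerate $Q$ executions, we secret-share the node among many one-time circuits, following bounded-collusion functional encryption [15] and the use of perfect hashing in broadcast encryption [11]. The reply of a node can be written as a *linear* function of secret coefficients, so the sharing needs no secure multiplication and adaptive simulation reduces to Gaussian elimination. Section 3.3 adds the puzzles.

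## 2 Preliminaries

We write $[k]=\{1,\dots,k\}$, and logarithms are binary. Addition of bit strings is over $\mathbb F_2$. For a string $p$ and a bit $b$, we write $pb$ for their concatenation. A simulator runs in polynomial time if its time is polynomial in the running times of $\mathsf{Obf}$ and $\mathsf{Eval}$ and in the total length of the adversary's queries.

The random oracle is a uniform function $H\colon\{0,1\}^*\to\{0,1\}$. We obtain $k$-bit outputs by setting $G(z)=(H(z,1),\dots,H(z,k))$, with an injective encoding of pairs. Answering a query $H(z,i)$ with all of $G(z)$ only helps the adversary. So we may assume that it queries $G$ and never repeats a query.

We use the Chernoff bound in the following form [23, Theorem 4.4]: if $X$ is binomial and $R\ge6\,\mathbb E[X]$, then $\Pr[X\ge R]\le2^{-R}$.

Identify $\{0,1\}^\ell$ with $\mathbb F_{2^\ell}$ through a basis. Let $\mathcal H$ be the distribution of the function that maps $x$ to the first coordinate of $\sum_{k<Q}a_kx^k$, for uniform $a_k\in\mathbb F_{2^\ell}$. Its values at up to $Q$ distinct points are independent uniform bits, also when the points are chosen adaptively.

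### 2.1 Circuits and Parameters

Gates have fan-in two and arbitrary truth tables. We hard-wire the description of $C$ into a universal circuit, using gates with constant truth tables. We may then assume that $C$ has $\ell\ge1$ inputs and $S=\mathrm{poly}(s)$ gates, that its outputs are gates, and that its wiring depends only on its shape. Only the truth tables are secret.

Let $\sigma=c\lceil\lambda+\log s\rceil$ for a sufficiently large constant $c$. Increasing $M$ by a factor $O(\sigma)$, we may assume that $M=2^m\ge100\sigma$, where $m=O(\sigma)$. Fix $T\le MN/1000$ and set
$$Q=2\sigma,\qquad t=\lceil14T/N\rceil+\sigma\le M/24,\qquad L=\ell(m+1)+S .$$
The construction does not depend on $T$ or $t$.

## 3 Obfuscator for General Circuits

In this section we prove Theorem 1.2. We proceed in three steps. We first analyze a network of idealized nodes, then implement the nodes by idealized boxes, and finally implement the boxes with the random oracle.

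### 3.1 Routing the Executions

An execution consists of $L$ steps, each producing one bit. For each of the $\ell$ input bits, there is an *input step* followed by $m$ *routing steps*. Afterwards there is one *gate step* for each gate, in topological order. We identify a wire of $C$ with the step that produces it.

A *transcript* is a bit string $p$ of length $j\in[L]$, whose $i$-th bit belongs to step $i$. Let $x(p)\in\{0,1\}^\ell$ consist of its input bits, padded with zeros. Its *position* $\mathrm{pos}(p)\in\{0,1\}^m$ consists of its last $m$ routing bits, padded on the left with zeros. The *nodes* are the pairs $(j,\rho)\in[L-1]\times\{0,1\}^m$. A transcript $p$ of length $j<L$ *sits at* the node $(j,\mathrm{pos}(p))$. Note that $\mathrm{pos}(pb)$ depends only on this node and on $b$.

For every step $j$ and position $\rho$, we choose a function $h_{j,\rho}\colon\{0,1\}^\ell\to\{0,1\}$. It is zero if $j$ is an input step or an output gate. Otherwise it is drawn independently from $\mathcal H$.

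Let $p$ sit at $\nu=(j,\rho)$ and let $x=x(p)$. If step $j+1$ is an input step, the *successors* of $p$ are $p0$ and $p1$. Otherwise $p$ has the single successor $p\beta_\nu(p)$, defined as follows.

- For a routing step, $\beta_\nu(p)=h_{j+1,\rho}(x)$.
- For a gate with truth table $\Gamma$ and input wires $u,v$,
$$\beta_\nu(p)=\Gamma\big(p_u+h_{u,\rho}(x),\;p_v+h_{v,\rho}(x)\big)+h_{j+1,\rho}(x).$$

A transcript is *valid* if it arises from $0$ or $1$ by repeatedly taking successors. Gate steps change neither $x(p)$ nor $\mathrm{pos}(p)$. Induction on the steps therefore gives the following.

**Observation 3.1.** *Distinct valid transcripts of the same length have distinct values $x(p)$. If $p$ is valid and $j\le|p|$ is a gate step, then*
$$p_j=\mathrm{val}_j(x(p))+h_{j,\mathrm{pos}(p)}(x(p)),$$
*where $\mathrm{val}_j(x)$ is the value of gate $j$ on input $x$. In particular, a valid transcript of length $L$ contains $C(x(p))$ in its output steps.*

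We describe the adversary's progress by the *exploration game*. Initially the transcripts $0$ and $1$ are *reached*. The adversary sees all reached transcripts and adaptively *touches* at most $t$ nodes. Whenever a reached transcript sits at a touched node, it is *expanded*, meaning that its successors become reached. Expansions take place one at a time, in a fixed order, until none remains. Each transcript is expanded at most once. The game stops with an *overflow* as soon as more than $Q$ reached transcripts sit at one node.

**Lemma 3.2.** *The exploration game can be simulated perfectly and in polynomial time with at most $Qt$ evaluations of $C$. The probability of an overflow is at most $LM2^{-\sigma}$.*

*Proof.* At most $Q$ transcripts are expanded at each touched node, so there are at most $Qt$ expansions. All reached transcripts are valid. By Observation 3.1, we can run the game while evaluating $h_{j+1,\rho}$ only during expansions at the node $(j,\rho)$, and these evaluations are at no more than $Q$ distinct points. Hence each expansion in a routing step or at a non-output gate appends a fresh uniform bit. At an output gate, it appends a bit of $C(x(p))$. This gives the simulation.

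We bound the probability of an overflow in the simulated game. Fix a node $(j,\rho)$. If the first $j$ steps contain fewer than $m$ routing steps, they contain only one input step, and at most two transcripts of length $j$ are ever reached.

Otherwise, let $j_0\ge1$ be maximal such that the steps $j_0+1,\dots,j$ contain $m$ routing steps. This window starts with a routing step, and any two input steps are separated by at least $m$ routing steps. So the window contains at most one input step. Consequently, a transcript of length $j_0$ has at most two descendants of length $j$, and their positions consist of routing bits from the window.

For every $k\in[Qt]$, sample an independent block of random bits before the game starts. Use it for the routing bits that the descendants of the $k$-th expanded transcript of length $j_0$ receive within the window. This does not change the distribution of the game. Each block determines at most two positions, each of them uniform. So it yields $\rho$ with probability at most $2/M$, independently of the other blocks.

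An overflow at $(j,\rho)$ requires at least $Q/2=\sigma$ blocks that yield $\rho$. This has probability at most
$$\binom{Qt}{\sigma}\Big(\frac2M\Big)^{\sigma}\le\Big(\frac{4et}{M}\Big)^{\sigma}\le2^{-\sigma}.$$
A union bound over the nodes concludes the proof. ∎

### 3.2 Implementing the Nodes

A *box* has a public name, a secret *key* and a secret *content*. For now we assume that it hands out its content exactly when presented with its key. A *label* is a uniform string of $\sigma$ bits, and all labels are independent.

Let $\mathbb K$ be a prime field with $LQ^2<|\mathbb K|\le2LQ^2$. For $\kappa\in\mathbb K$, define the fingerprint $f_\kappa(p)=\sum_ip_i\kappa^i$. Two distinct transcripts of equal length have equal fingerprints for at most $L$ values of $\kappa$. Summing over pairs gives the following.

**Observation 3.3.** *For every set of at most $Q$ transcripts of equal length, some $f_\kappa$ is injective on this set.*

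Each node $\nu=(j,\rho)$ has a *server* $(\nu,\kappa,f)$ for every $(\kappa,f)\in\mathbb K^2$. A transcript $p$ at $\nu$ *uses* the servers $(\nu,\kappa,f_\kappa(p))$, for $\kappa\in\mathbb K$. Each server has input labels $K_{\nu,\kappa,f}[i,b]$ for $i\in[j]$ and $b\in\{0,1\}$. The *ticket* of $p$ is
$$\mathrm{Tk}(p)=\big(K_{\nu,\kappa,f_\kappa(p)}[i,p_i]\big)_{\kappa\in\mathbb K,\;i\in[j]} .$$
Transcripts of length $L$ have the empty ticket. The *reply* of $\nu$ to $p$ is
$$F_\nu(p)=\begin{cases}\big(\mathrm{Tk}(p0),\ \mathrm{Tk}(p1)\big)&\text{if step }j+1\text{ is an input step},\\[2pt] \big(\beta_\nu(p),\ \mathrm{Tk}(p\beta_\nu(p))\big)&\text{otherwise.}\end{cases}$$

We first separate the public part of this function from its secret part.

**Lemma 3.4.** *For every $j\in[L-1]$, there is a circuit of size $\mathrm{poly}(s,\sigma)$, depending only on public parameters, that computes functions $e_1,\dots,e_E\colon\{0,1\}^j\to\{0,1\}$ with the following property. For every node $\nu=(j,\rho)$, the obfuscator can compute, in time $\mathrm{poly}(s,\sigma)$, bit strings $W_1,\dots,W_E$ such that*
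$$F_\nu(p)=\sum_{i=1}^Ee_i(p)\,W_i\qquad\text{for all }p\text{ at }\nu .$$

*Proof.* Let $\mathcal B$ consist of the following functions of $p$:

- the constant $1$ and the bits $p_i$;
- the coordinates of the powers $x(p)^k$, for $k<Q$;
- the indicators $[f_\kappa(pb)=f]$, for $\kappa,f\in\mathbb K$ and $b\in\{0,1\}$.

Let $e_1,\dots,e_E$ be all products of four members of $\mathcal B$, with repetitions allowed.

Each function $h_{u,\rho}(x(p))$ is an $\mathbb F_2$-linear combination of members of $\mathcal B$. A truth table on two bits is a polynomial of degree at most two. Hence $\beta_\nu$ is a polynomial of degree at most two in the members of $\mathcal B$.

Fix $b\in\{0,1\}$ and suppose $j+1<L$. The node $\nu'$ of $pb$ is the same for all $p$ at $\nu$, and the entry $(\kappa,i)$ of $\mathrm{Tk}(pb)$ equals
$$\sum_{f\in\mathbb K}[f_\kappa(pb)=f]\cdot\Big(\big(1+(pb)_i\big)K_{\nu',\kappa,f}[i,0]+(pb)_i\,K_{\nu',\kappa,f}[i,1]\Big).$$
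This also has degree at most two. Finally,
$$\mathrm{Tk}(p\beta_\nu(p))=(1+\beta_\nu(p))\,\mathrm{Tk}(p0)+\beta_\nu(p)\,\mathrm{Tk}(p1)$$
has degree at most four. Expanding these expressions yields the strings $W_i$. ∎

We now define the boxes of a node $\nu$. Choose strings $W_{\kappa,i}$ and $R_{\kappa,f,i}$ uniformly, and independently of the other nodes, subject to
$$\sum_{\kappa}W_{\kappa,i}=W_i\quad\text{for all }i,\qquad\qquad\sum_iR_{\kappa,f,i}=0\quad\text{for all }\kappa,f.\tag{1}$$
Each server $(\nu,\kappa,f)$ has its own copy of the public circuit from Lemma 3.4, with one label for every wire and every value of that wire. The input wires carry the labels $K_{\nu,\kappa,f}[i,b]$. The server has two kinds of boxes.

- There is a *gate box* for every gate and every pair of input values. Its key is the corresponding pair of input labels, and its content is the label of the resulting output value.
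- There is an *output box* for every $i\in[E]$ and $b\in\{0,1\}$. Its key is the label of value $b$ on output wire $i$, and its content is $bW_{\kappa,i}+R_{\kappa,f,i}$.

**Lemma 3.5.** *Given $\mathrm{Tk}(0)$ and $\mathrm{Tk}(1)$, one can compute $C(x)$ for any $x$ by opening $\mathrm{poly}(s,\sigma)$ boxes.*

*Proof.* Suppose that we hold $p$ and $\mathrm{Tk}(p)$. In each server used by $p$, we follow the evaluation of the public circuit on $p$ through the gate boxes. We then open the output boxes $(i,e_i(p))$. By (1), their contents sum to
$$\sum_\kappa\sum_i\big(e_i(p)W_{\kappa,i}+R_{\kappa,f_\kappa(p),i}\big)=\sum_ie_i(p)W_i=F_\nu(p).$$
This gives the successors of $p$ and their tickets. Choosing the bits of $x$ in the input steps, we arrive at a valid transcript of length $L$, and Observation 3.1 applies. ∎

For security, consider the *box game*. The adversary receives $\mathrm{Tk}(0)$ and $\mathrm{Tk}(1)$. It makes at most $T$ *attempts*, which concern at most $t$ distinct boxes. An attempt names a box and proposes a key. It is answered by the content if the key is correct, and by $\bot$ otherwise.

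For the analysis, we run an exploration game alongside. Before an attempt is answered, the node of its box is touched and all resulting expansions are carried out. We call the following labels *released*:

- in a server used by exactly one reached transcript $p$, the labels of the wire values on input $p$;
- in a server used by two or more reached transcripts, all labels.

Released labels stay released, and they include the tickets of all reached transcripts. A box is *available* if all labels in its key are released. The content of an available gate box is a released label.

The next lemma says that the available output boxes reveal only the replies to reached transcripts. Fix a node $\nu$ and regard the bits of $W=(W_1,\dots,W_E)$ as formal variables. Let $U$ consist of the free variables in (1), say the bits of the $W_{\kappa,i}$ with $\kappa\ne0$ and of the $R_{\kappa,f,i}$ with $i\ne1$. Every bit in an output box of $\nu$ is then a publicly known linear form in $(W,U)$.

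**Lemma 3.6.** *Let $P$ be the set of reached transcripts at $\nu$, and assume $|P|\le Q$. Let $\mathcal R$ be the set of linear forms given by the bits of $\sum_ie_i(p)W_i$, for $p\in P$. If a linear combination $\psi$ of bits of available output boxes of $\nu$ does not involve $U$, then $\psi\in\mathrm{span}(\mathcal R)$.*

*Proof.* Take any assignment to $W$ on which all forms in $\mathcal R$ vanish. It suffices to show that $\psi(W)=0$.

By Observation 3.3, some $f_{\kappa^*}$ is injective on $P$. Set $W_{\kappa^*,i}=W_i$, and $W_{\kappa,i}=0$ for $\kappa\ne\kappa^*$. For each $p\in P$, set
$$R_{\kappa^*,f_{\kappa^*}(p),i}=e_i(p)W_i ,$$
and set all other $R_{\kappa,f,i}$ to zero. This is well defined by injectivity, and it satisfies (1) because $\mathcal R$ vanishes on $W$.

All output boxes with $\kappa\ne\kappa^*$ now contain zero. A server $(\nu,\kappa^*,f)$ is used by at most one $p\in P$. If it is used by none, it has no available boxes. Otherwise its available output boxes are the boxes $(i,e_i(p))$, and they contain zero as well. Thus $\psi(W)=0$. ∎

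**Lemma 3.7.** *The box game can be simulated in polynomial time, up to statistical distance $(T+LM)2^{-\sigma}$, with at most $Qt$ evaluations of $C$.*

*Proof.* Consider the *restricted game*, which stops at an overflow and answers every attempt at an unavailable box by $\bot$. Let $Z$ consist of all functions $h_{j,\rho}$ and all labels. For the given circuit, $Z$ determines the vector $W$ of every node.

We first show that, for every fixed $Z$, the restricted game is simulated perfectly by a procedure that reads only the reached transcripts and the released labels. The procedure can check whether a box is available, verify the key of an available box, and return the content of an available gate box.

Now suppose that an available output box of $\nu$ is opened. Since $\nu$ is touched, all reached transcripts at $\nu$ have been expanded. So the procedure knows their successors and the tickets of these successors, and hence the values of all forms in $\mathcal R$. It produces the content one bit at a time. Let $\varphi$ be the form of the current bit, and let $\mathcal O$ be the set of forms at $\nu$ that were answered earlier.

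- If $\varphi\in\mathrm{span}(\mathcal O\cup\mathcal R)$, it computes the value by Gaussian elimination.
- Otherwise, it returns a fresh uniform bit.

The first answer is clearly correct. In the second case, the $U$-part of $\varphi$ is linearly independent of the $U$-parts of the forms in $\mathcal O$. Indeed, otherwise some $\psi\in\varphi+\mathrm{span}(\mathcal O)$ would not involve $U$, and Lemma 3.6 would put us in the first case. Conditioned on $Z$ and the history, the variables $U$ of $\nu$ are uniform on the solutions of the equations given by $\mathcal O$. So the true bit is uniform as well.

Now let $Z$ be random again. The procedure accesses the functions $h_{j,\rho}$ only through the exploration game, and it can sample each label when that label is released. It touches at most $t$ nodes. By Lemma 3.2, it can be run with at most $Qt$ evaluations of $C$, and it overflows with probability at most $LM2^{-\sigma}$.

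The procedure never reads an unreleased label, and it is perfect for every fixed $Z$. Hence, in the restricted game, an unreleased label is uniform conditioned on the history. An attempt at an unavailable box therefore proposes the correct key with probability at most $2^{-\sigma}$. The box game and the restricted game agree until this happens or an overflow occurs. A union bound over the attempts concludes the proof. ∎

### 3.3 Handling the Boxes with Puzzles

We can now state the obfuscator. Pad all contents to a common length $\mathrm{poly}(s,\sigma)$, and let the outputs of $G$ be $\sigma$ bits longer.

**Obfuscation.** Sample the boxes of Section 3.2. For every box $\gamma$, with key $k_\gamma$ and content $c_\gamma$, choose a uniform $\pi_\gamma\in[N]$ and compute
$$y_\gamma=G(\gamma,k_\gamma,\pi_\gamma)+(0^\sigma\,\|\,c_\gamma).$$
Output $\mathrm{Tk}(0)$, $\mathrm{Tk}(1)$ and all strings $y_\gamma$, ordered by the names of the boxes.

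**Evaluation.** Follow Lemma 3.5. To open $\gamma$ with the key $k_\gamma$, find the first $\pi\in[N]$ for which $y_\gamma+G(\gamma,k_\gamma,\pi)$ begins with $0^\sigma$, and take the remaining bits as the content.

**Lemma 3.8.** *The view of an adversary that receives the obfuscated program and makes at most $T$ queries can be simulated, up to distance $2^{-\sigma}$, by a polynomial-time player of the box game.*

*Proof.* The points $(\gamma,k_\gamma,\pi_\gamma)$ are distinct. So we may equivalently choose the strings $y_\gamma$ uniformly and define $G$ at these points as $y_\gamma+(0^\sigma\|c_\gamma)$.

The player samples all $y_\gamma$ and $\pi_\gamma$, and hands the $y_\gamma$ and its two tickets to the adversary. We say that a query $(\gamma,k,\pi)$ *solves* $\gamma$ if $\pi=\pi_\gamma$. On such a query, the player makes the attempt $(\gamma,k)$. If it receives $c_\gamma$, it answers $y_\gamma+(0^\sigma\|c_\gamma)$. In all other cases, it answers with a fresh uniform string. This simulation is perfect, except that the player must stop if more than $t$ boxes are solved.

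Call a box *heavy* if more than $N/2$ queries name it. There are at most $2T/N$ heavy boxes. Every other solved box is first solved by a query preceded by fewer than $N/2$ queries to that box. As long as $\gamma$ is unsolved, $\pi_\gamma$ is uniform among the values not yet tried. So each such query succeeds with conditional probability at most $2/N$.

The number of these successes is thus dominated by a binomial variable with mean $2T/N$. By the Chernoff bound, it is less than $12T/N+\sigma$ with probability at least $1-2^{-\sigma}$. In that case, at most $t$ boxes are solved. ∎

*Proof of Theorem 1.2.* There are fewer than $LM$ nodes, each with $\mathrm{poly}(s,\sigma)$ boxes. Together with Lemma 3.4, this gives the running time of $\mathsf{Obf}$. The running time of $\mathsf{Eval}$, with random access to the program, follows from Lemma 3.5. Evaluation fails only if a wrong $\pi$ passes the test for some box, which has probability at most $MN\cdot\mathrm{poly}(s,\sigma)\,2^{-\sigma}$.

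The simulator runs the player of Lemma 3.8 against the simulated box game of Lemma 3.7. The resulting view is within distance $(1+T+LM)2^{-\sigma}$ of the real view. By our choice of $\sigma$, both error terms are at most $2^{-\lambda}$. The simulator evaluates $C$ at most $Qt=O(\sigma^2+\sigma T/N)$ times. ∎

## 4 Matching Attack

This section contains the proof of Theorem 1.3. Following Canetti, Kalai and Paneth [10], we evaluate the program until its further evaluations rarely depend on unknown queries of the obfuscator.

**Lemma 4.1.** *Consider an obfuscator with error $\eta$, in which $\mathsf{Obf}$ makes at most $a$ queries and $\mathsf{Eval}$ makes at most $b$ queries. From $\mathsf{Obf}^H(C)$, one can compute with at most $10ab$ queries, and in polynomial time, a randomized program $D$ without oracle such that*
$$\Pr[D(x)=C(x)]\ge 9/10-\eta .$$
*The probability is over the entire experiment and a fresh uniform input $x$.*

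*Proof.* Choose $k$ uniformly from $\{0,\dots,10a\}$. Evaluate the obfuscated program on $k$ independent uniform inputs, and record the list $\Lambda$ of all queries and answers. The program $D$ runs $\mathsf{Eval}$. It answers a query from $\Lambda$ where possible, and otherwise with a fresh random bit, consistently on repeated queries.

Imagine $10a+1$ independent evaluations with the real oracle. Each query of $\mathsf{Obf}$ is asked for the first time in at most one of them. Hence, with probability at least $9/10$, evaluation number $k+1$ asks no query of $\mathsf{Obf}$ outside $\Lambda$.

Conditioned on the execution of $\mathsf{Obf}$ and on the first $k$ evaluations, all oracle entries not yet queried are independent and uniform. So we can couple evaluation $k+1$ with a run of $D$ such that they agree until the former asks a query of $\mathsf{Obf}$ outside $\Lambda$. The claim follows. ∎

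*Proof of Theorem 1.3.* If one-way functions exist, there is a pseudorandom function with $\lambda$-bit inputs and one-bit outputs [14, 17]. Let $C$ compute it under a random key. Suppose that the obfuscator is $(10ab,1/10)$-ideal, and run the algorithm of Lemma 4.1 against the simulator.

This takes polynomial time and uses $C$ only as a black box. The resulting program predicts $C$ on a fresh uniform input with probability at least $9/10-1/10-1/10=7/10$. For a truly random function, this probability is at most $1/2+o(1)$. This contradicts pseudorandomness. ∎

## 5 Applications to Encryption

Theorem 1.2 lets us replace an obfuscated circuit by black-box access in a security proof, provided that the adversary makes at most $MN/1000$ oracle queries. We give two examples.

In *witness encryption* [12], a bit $\mu$ is encrypted under a Boolean circuit $\phi$, and any satisfying assignment of $\phi$ decrypts.

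**Corollary 5.1.** *In the random oracle model, there is a witness encryption scheme with encryption time $M\cdot\mathrm{poly}(|\phi|,\lambda)$ and decryption time $N\cdot\mathrm{poly}(|\phi|,\lambda)$, with the following property. From any adversary that makes at most $MN/1000$ queries and distinguishes encryptions of $0$ and $1$ with advantage $\varepsilon$, one can extract a satisfying assignment with probability at least $\varepsilon-2^{1-\lambda}$ and polynomial overhead. In particular, $\varepsilon\le2^{1-\lambda}$ if $\phi$ is unsatisfiable.*

*Proof.* The ciphertext is the obfuscation of $C_\mu(w)=\mu\wedge\phi(w)$. The extractor runs the adversary against the simulator, answers all evaluations by $0$, and outputs the first evaluated input that satisfies $\phi$. The simulations for $\mu=0$ and $\mu=1$ coincide until such an input occurs. Each is within distance $2^{-\lambda}$ of the corresponding real view. ∎

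In *identity-based encryption*, one public key serves all identities, and the owner of the master secret issues a decryption key for each of them. We consider selective security: the adversary names its target identity in advance and may request the keys of arbitrarily many other identities.

**Corollary 5.2.** *Assume that one-way functions exist, and let $M,N\le\mathrm{poly}(\lambda)$. In the random oracle model, there is an identity-based encryption scheme with setup time $M\cdot\mathrm{poly}(\lambda)$ and encryption time $N\cdot\mathrm{poly}(\lambda)$, for polynomials independent of $M$ and $N$. It is selectively secure against all polynomial-time adversaries that make at most $MN/1000$ oracle queries.*

*Proof.* Let $\Phi$ be a pseudorandom function with $\lambda$-bit keys and outputs. The master secret is a pair of keys $k_0,k_1$, and the key of identity $u$ is $k(u)=\Phi_{k_1}(u)$. The public key is the obfuscation of
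$$C(u,r)=\big(z,\ \Phi_{k(u)}(z)\big),\qquad\text{where }z=\Phi_{k_0}(u,r).$$
To encrypt $\mu\in\{0,1\}^\lambda$ to $u$, evaluate the public key at $(u,r)$ for a uniform $r\in\{0,1\}^\lambda$, and send $(z,\ \Phi_{k(u)}(z)+\mu)$. The holder of $k(u)$ can decrypt.

In the security experiment, compute the challenge for the target $u^*$ directly from $C$, and then replace the public key and the oracle by the simulator. This changes the experiment by at most $2^{1-\lambda}$. The experiment now runs in polynomial time and uses $\Phi_{k_0}$, $\Phi_{k_1}$ and $\Phi_{k(u^*)}$ only as black boxes. Replace them by random functions, in this order.

The pad of the challenge is then uniform and independent of the rest of the view, unless the simulator evaluates $C$ at some $(u^*,r)$ that yields the challenge value of $z$. This requires guessing the challenge's $r$ or hitting a given $\lambda$-bit value of a random function. Both events have negligible probability. ∎
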